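\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
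\DeclareMathOperator{\Ad}{Ad}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Torus actions on compact foliated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\bigskip
\noindent{\bf Introduction}
\medskip

Let $X$ be a compact manifold with a foliation $\CF$ of codimension $d$. Let an abelian Lie group $A$ act locally freely on $X$, permuting the leaves, with no orbit direction tangent to a leaf. All data are $C^\infty$. Write $\nu$ for the bundle normal to both leaves and orbits, and $A^-$ for the set of elements of $A$ which contract $\nu$. We prove the identity of distributions on $A^-$
\begin{equation}\label{main}
\sum_q(-1)^q\tr\big(\,\cdot\mid H^q(\CF)\big)=\sum_{a\in A^-}L(a)\,\delta_a .
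\end{equation}
Here $H^q(\CF)$ is the tangential cohomology, and the trace is the sum of the characters of $A$ occurring in it, with their algebraic multiplicities. We show that $O(R^d)$ of these characters have size at most $R$, and that their generalized eigenspaces embed in the reduced cohomology and span a dense subspace. The Lefschetz number
$$
L(a)=\sum_Z\frac{\ind(a,Z)}{\det(1-Da\mid\nu)}
$$
is a finite sum over pieces $Z$ of the fixed point set of $a$, which may be arbitrarily degenerate (see sect.~\ref{indices}). The cohomology may be twisted by any equivariant bundle which is flat along the leaves. The precise statements are Theorem~\ref{first} and Proposition~\ref{dense}.

Deitmar \cite{D1} proved such a formula, with the left hand side expressed by representation theory, for compact quotients $\Gamma\bs G$. There $G$ is a semidirect product of a semisimple and an abelian group subject to a freeness condition, and $\Gamma$ is a semidirect product of lattices with weakly neat semisimple part. The later paper \cite{D2} treats semisimple groups. Theorem~\ref{third} below holds for every Lie group and every uniform lattice. It allows non-unitary twists and needs fewer derivatives of the test function.

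For the unstable foliation of an Anosov flow, (\ref{main}) is the conjecture of Guillemin \cite{Gu} and Patterson \cite{Pa}; see \cite[sect.~4]{D3} and, for diffeomorphisms, \cite[formula (1)]{DD}. To our knowledge it was known only for algebraic systems, namely on locally symmetric spaces \cite{Ju,D2} and on nilmanifolds \cite{DD}. Theorem~\ref{second} proves it, in any rank, whenever the unstable foliation is smooth, as the definition of the cohomology presupposes. Formulae of this type fail for general foliations \cite{DS}. When $\nu=0$ we have a Lie foliation, and for these a Lefschetz formula is proven in \cite{AK} by leafwise Hodge theory.

The proof uses transfer operators in place of representation theory. Such operators are known to be nuclear for real analytic systems \cite{Ru}, and trace formulae for Ruelle resonances hold in Gevrey and somewhat larger classes \cite{J2,J3}. They can fail for $C^\infty$ hyperbolic maps \cite{J1}. Our first step is therefore to show that the transverse structure of $\CF$ is automatically real analytic. This builds on the normal forms of Sternberg \cite{St} and Guysinsky and Katok \cite{GK}. The second step replaces the action, up to chain homotopy, by a finite matrix of transfer operators. Averaging over $A$ to obtain a discrete joint spectrum is an idea used in \cite{GGHW}, and the weighted Fourier estimates are in the spirit of \cite{J1}.

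Two things are not covered. We say nothing about foliations which are merely H\"older. Also, for non-minimal parabolics $MAN$, the formula of \cite{D1} allows twists by representations of a maximal compact subgroup of $M$ which do not extend to $M$. These do not define a tangential complex and we do not treat them.

\section{Transverse charts}\label{charts}

Let $X$ be a compact Riemannian manifold of dimension $n$ without boundary and $\CF$ a smooth foliation of codimension $d\ge1$. Let $A$ be an abelian Lie group of dimension $r\ge0$ with identity component $A^0$ and Lie algebra $\fa$. Fix linear coordinates $s_1,\dots,s_r$ on $\fa$ and the corresponding Haar measure on $A$. Throughout we {\bf assume}:
\begin{itemize}
\item[{\bf (A1)}] $A$ acts smoothly on $X$ and maps leaves to leaves, and $\fa\to T_xX/T_x\CF$ is injective for every $x$.
\end{itemize}
Put $\nu=TX/(T\CF\oplus\fa)$. Let $A^-$ be the open set of all $a\in A$ such that some positive power of the differential $Da$ has norm $<1$ on $\nu$.
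\begin{itemize}
\item[{\bf (A2)}] $A^-$ is not empty.
\end{itemize}
Further let $E$ be a complex vector bundle on $X$ with a flat connection along $\CF$ and a lift of the action which preserves the connection.

The bundle $E$ descends to the local leaf spaces, on which $\fa$ acts by commuting independent vector fields. So locally there is a submersion $w=(z,t)$ to $\R^{d-r}\times\fa$ which defines $\CF$ and satisfies $w(e^sx)=w(x)+(0,s)$ for small $s$. There is also a trivialization $v$ of $E$ which is flat along $\CF$ and $\fa$-invariant. We call $\kappa=(z,t,v)$ a {\bf chart}. The fibres of $w$ are the {\bf plaques}, and $[x]$ denotes the plaque through $x$. Changes of charts, and elements of $A$ written in charts, locally have the form
\begin{equation}\label{adm}
(z,t,v)\mapsto\big(g(z),\,t+c(z),\,M(z)v\big).
\end{equation}
Local diffeomorphisms of this form will be called {\bf admissible}.

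Fix once and for all a splitting $\CN:=TX/T\CF=\nu\oplus\fa$. Given finitely many charts $(w_i,v_i)$ covering $X$ and a subordinate partition of unity $(\varrho_i)$, put
$$
\kappa_x=(w_x,v_x)=\sum_i\varrho_i(x)\Big((D_xw_i)^{-1}\big(w_i-w_i(x)\big),\ v_i(x)^{-1}v_i\Big).
$$
This is a chart with values in $\CN_x\times E_x$ on a ball of fixed radius around $x$, and it depends smoothly on $x$. The map $w_x=(z_x,t_x)$ vanishes at $x$, and its differential there is the projection onto $\CN_x$. We call the $\kappa_x$ {\bf centred charts} and define admissible maps by
$$
\kappa_y=\Pi_{y,x}\circ\kappa_x\quad(y\text{ near }x),\qquad \kappa_{ax}\circ a=\Phi_{a,x}\circ\kappa_x .
$$

\begin{proposition}\label{analytic}
Let $f\in A^-$. Then $X$ can be covered by charts in which $f$ and all changes of charts are real analytic.
\end{proposition}

\prf
Let $\CV$ be the real vector bundle $\nu\oplus(\R\oplus\fa\oplus E)$. We identify (\ref{adm}) with the map
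$$
(z,\xi_0,t,v)\mapsto\big(g(z),\,\xi_0,\,t+\xi_0c(z),\,M(z)v\big),
$$
which is linear in $\xi=(\xi_0,t,v)$. Let $F_x$ be $\Phi_{f,x}$ followed by the homothety $\xi\mapsto\varepsilon\xi$. The homothety commutes with admissible maps, so
\begin{equation}\label{equiv}
F_y\,\Pi_{y,x}=\Pi_{fy,fx}\,F_x .
\end{equation}
We have $F_x(0)=0$. For small $\varepsilon$ and a suitable metric on $\CV$ there is $\theta<1$ with $\|DF_x(0)\|<\theta$ for all $x$. Choose $\Lambda>1$ larger than $\|Df\|$ and all $\|DF_x(0)^{-1}\|$, and then $K$ with $\Lambda^2\theta^K<1$. Let $J_x$ be the Taylor polynomial of degree $K$ of $F_x$. Choose $\delta>0$ such that $\|DF_x\|\le\theta$ on the real ball of radius $3\delta$, and
$$
\Lambda^{-1}|\zeta-\zeta'|\le|J_x\zeta-J_x\zeta'|\le\theta|\zeta-\zeta'|
$$
on the complex ball of that radius. All estimates below are uniform in $x$.

\smallskip
{\it Step 1: a polynomial form for $f$.}
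Write $F^k_x=F_{f^{k-1}x}\circ\dots\circ F_x$ and define $J_x^k$ likewise. By the lower Lipschitz bound,
$$
G_k(\zeta,\zeta')=(J_x^k)^{-1}\big(J^k_x\zeta+\Lambda^{-k}\zeta'\big)-\zeta
$$
is defined and holomorphic for $|\zeta|<2\delta$, $|\zeta'|<\delta$. It is real at real points and $|G_k|\le|\zeta'|$. Put $\Delta_k=(F_{f^kx}-J_{f^kx})\circ F_x^k$. Since $|\Delta_k(\zeta)|\le C(\theta^k|\zeta|)^{K+1}$, we have $\sum_k\Lambda^{k+1}|\Delta_k|<\delta/2$ on a small real ball. There the recursion
$$
h^0_x={\rm id},\qquad h_x^{k+1}=h_x^k+G_{k+1}\big(h_x^k,\Lambda^{k+1}\Delta_k\big)
$$
is well defined, and it gives the admissible maps $h^k_x=(J^k_x)^{-1}F^k_x$.

The chain rule and induction on $j$ give $\|F_x^k\|_{C^j}\le C_j\theta^k$, hence $\|\Delta_k\|_{C^j}\le C_j\theta^{(K+1)k}$. By Cauchy's inequalities each derivative of $G_k$ is bounded uniformly in $k$ at the points in question, and the derivatives in $\zeta$ alone are $O(|\zeta'|)$. So if the $h^k_x$ are bounded in $C^{j-1}$, then
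$$
\|h_x^{k+1}-h_x^k\|_{C^j}\le C_j'\,(\Lambda\theta^{K+1})^k\big(1+\|h^k_x\|_{C^j}\big).
$$
By induction on $j$ the $h_x^k$ converge in $C^\infty$ to a map $h_x$. As $Dh^k_x(0)=1$, all these maps are invertible on a fixed ball, and the inverses converge uniformly. The map $h_x$ is admissible, and $J_xh_x^{k+1}=h^k_{fx}F_x$ gives $J_xh_x=h_{fx}F_x$. So $f$ is polynomial in the charts $h_x\kappa_x$ and $h_{fx}\kappa_{fx}$.

\smallskip
{\it Step 2: the changes of charts.}
It remains to show that the uniform limit $\Pi^\infty_{y,x}$ of the maps $\Pi^k_{y,x}=h_y^k\Pi_{y,x}(h^k_x)^{-1}$ is analytic on a fixed ball, for $y$ within a fixed distance of $x$. Fix a metric connection $\nabla$ on $\CV$. For $u\in T_xX$ let $\omega^k_x(u)$ be the covariant derivative of $y\mapsto\Pi^k_{y,x}$ at $y=x$ in the direction $u$. It is a vector field on a fixed ball in $\CV_x$. Differentiating $J_y\Pi^{k+1}_{y,x}=\Pi^k_{fy,fx}J_x$ we get $\omega^{k+1}=\CL\omega^k+b$, where
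$$
(\CL\omega)_x(u)=(DJ_x)^{-1}\cdot\omega_{fx}(Df\,u)\circ J_x,\qquad b_x(u)=-(DJ_x)^{-1}\nabla_uJ .
$$
For the norm $\sup|\omega_x(u)(\zeta)|/(|u||\zeta|^K)$, on the real or on the complex ball, we have $\|\CL\|\le\Lambda^2\theta^K<1$.

Differentiating (\ref{equiv}) in the same way shows that $\omega^1-\omega^0=O(|\zeta|^K)$. Let $\pi$ be the Taylor polynomial of degree $K-1$ of $\omega^0$ in $\zeta$. Then $\CL\pi+b-\pi$ is holomorphic and $O(|\zeta|^K)$, and
$$
\omega^k=\pi+\CL^k(\omega^0-\pi)+\sum_{i<k}\CL^i(\CL\pi+b-\pi).
$$
So on the real ball $\omega^k$ converges uniformly to a limit $\omega^\infty$ which is continuous in $(x,u)$ and extends boundedly and holomorphically to the complex ball.

Let $x(\tau)$ be a short geodesic. By the cocycle property of $\Pi^k$, the curve $\zeta(\tau)=\Pi^k_{x(\tau),x(0)}\zeta(0)$ solves $\nabla_\tau\zeta=\omega^k(\dot x)(\zeta)$. Passing to the limit in the integrated equation gives the same for $k=\infty$. The solutions of the limit equation depend holomorphically on the initial value, and the claim follows.
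\qed

\section{Indices of fixed point sets}\label{indices}

For $a\in A^-$ and $x\in\Fix(a)$ put
$$
\wt(a,x)=\frac{\tr(a^{-1}\mid E_x)}{\det(1-Da\mid\nu_x)} .
$$

\begin{lemma}\label{fix}
Let $a\in A^-$. No other element sufficiently close to $a$ has a fixed point. If $x_0\in\Fix(a)$, then $a$ fixes the plaques $e^\tau[x_0]$ for small $\tau\in\fa$, and these contain all fixed points near $x_0$. The function $\wt(a,\cdot)$ is locally constant on $\Fix(a)$.
\end{lemma}

\prf
In a chart centred at $x_0$ the element $ae^s$ acts by $(g(z),t+s+c(z),M(z)v)$, where $g(0)=0$, $c(0)=0$ and $g$ is a contraction for a suitable norm. A plaque is fixed exactly if $z=0$ and $s=0$, and the weight is then $\tr M(0)^{-1}/\det(1-Dg(0))$. The first assertion follows by compactness of $X$.
\qed

For $x$ near $x_0\in\Fix(a)$ put $\vartheta(x)=-t_x(x_0)\in\fa$. On $e^\tau[x_0]$ this function equals $\tau$. Replacing $x_0$ by a nearby fixed point changes $\vartheta$ by a constant. So $d\vartheta=(\eta_1,\dots,\eta_r)$ is a tuple of closed $1$-forms defined near $\Fix(a)$.

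A {\bf Thom form} is a closed $n$-form $\Theta$ on $X\times X$, twisted by the orientation bundle of the first factor, which is supported near the diagonal and has integral $1$ over each $X\times\{y\}$. Put $\Psi(x,s)=(x,ae^sx)$. For $Z$ open and closed in $\Fix(a)$ define the {\bf index}
$$
\ind(a,Z)=\int\Psi^*\Theta\wedge\eta_1\wedge\dots\wedge\eta_r .
$$
The integral is over a small neighbourhood of $Z\times\{0\}$ in $X\times\fa$, and $\Theta$ is supported so close to the diagonal that the integrand has compact support there.

By Stokes' theorem the index does not depend on $\Theta$. Nor does it depend on the centred charts: the difference of two versions of $\vartheta$ is independent of $x_0$, so the $\eta_i$ change by exact forms. For $r=0$ we get the usual fixed point index. The {\bf Lefschetz number} of $a$ is
$$
L(a)=\sum_Z\ind(a,Z)\wt(a,Z),
$$
where $Z$ runs through the finitely many level sets of $\wt(a,\cdot)$.

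\begin{proposition}\label{clean}
Let $Z$ be a component of $\Fix(a)$ which is a submanifold, and assume that $1-Da$ is invertible on $TX/TZ$. Then
$$
\ind(a,Z)=\sgn\det(1-Da\mid TX/TZ)\cdot\Eul(Z),
$$
where $\Eul(Z):=\int_Ze(TZ/\fa)\wedge\eta_1\wedge\dots\wedge\eta_r$ and $e$ is the Euler class.
\end{proposition}

\prf
Along $Z$ we have $TX=Q\oplus W\oplus\fa$ with $Q=TZ\cap T\CF\cong TZ/\fa$ and $W={\rm im}(1-Da)$. Identify a neighbourhood of the diagonal with a disc bundle in $TX$ by $(x,x')\mapsto-\exp_x^{-1}x'$, and a neighbourhood of $Z$ with a disc bundle in $W$. Then $\Psi$ becomes the section $(y,s)\mapsto(0,(1-Da)y,-s)$ up to terms of second order. These can be deformed away without creating zeros.

The Thom class is the product of those of the three summands. The first pulls back to $e(Q)$, and the second integrates over the fibre to the sign of the determinant. The third integrates to $(-1)^r$, and this sign cancels on moving it past $\eta_1\wedge\dots\wedge\eta_r$.
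\qed

If $Z$ is one $A^0$-orbit, then $\Eul(Z)=\vol(Z)$. If $A^0$ acts on $Z$ through a free action of a compact torus, then $\Eul(Z)$ is the volume of that torus times $\chi(Z/A^0)$. By the Leray--Hirsch theorem the last factor is the de-twisted Euler characteristic $\chi_r(Z)$ of \cite{D1}.

\section{Transfer operators}\label{transfer}

Let $\Omega^q$ be the Fr\'echet space of smooth sections of $\wedge^qT^*\CF\otimes E$. Write $H^q=H^q(\CF,E)$ for the cohomology of the leafwise differential and $\bar H^q$ for its maximal Hausdorff quotient, the reduced cohomology. The group $A$ acts by pull-back and $\fa$ acts by Lie derivatives. For a test function $\ph$ and a continuous character $\la:A\to\C^\times$ put
$$
L_\ph=\int_A\ph(a)\,a^*\,da,\qquad\hat\ph(\la)=\int_A\ph(a)\la(a)\,da .
$$
Let $H^q_\la$ be the space of classes killed by some power of each of the operators $a^*-\la(a)$, $a\in A$, and $s-d\la(s)$, $s\in\fa$. Define $\bar H_\la^q$ in the same way.

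We first need a finite rank substitute for the identity of the de Rham complex.

\begin{lemma}\label{whitney}
For every small $\epsilon>0$ there are finitely many points $x_j\in X$, smooth forms $\alpha_j$ of degree $q_j$ and smooth twisted forms $\beta_j$ of degree $n-q_j$, supported in the balls $B(x_j,\epsilon)$, with the following properties.
\begin{itemize}
\item[(i)] The operator $Su=\sum_j\alpha_j\int u\wedge\beta_j$ satisfies $1-S=dh+hd$. Here $h$ is continuous on smooth forms, and the germ of $hu$ at $x$ depends only on $u|_{B(x,\epsilon)}$.
\item[(ii)] $\sum_{q_j=q}|\alpha_j|\le C\epsilon^{-q}$ and $\int|\beta_j|\le C\epsilon^{q_j}$, where $C$ depends only on $X$.
\item[(iii)] $\Theta(x,y)=\sum_j(-1)^{q_j}\alpha_j(y)\wedge\beta_j(x)$ is a Thom form.
\end{itemize}
\end{lemma}

\prf
Let $\epsilon'$ be a small fixed multiple of $\epsilon$. The balls of radius $2\epsilon'$ around a maximal $\epsilon'$-separated set form a cover of bounded multiplicity. A subordinate partition of unity with derivatives $O(1/\epsilon)$ defines a map $\varrho$ from $X$ to the nerve $\Sigma$. Embed $X$ in a euclidean space, interpolate the centres affinely and retract to $X$. This gives $b:\Sigma\to X$, smooth with derivative $O(\epsilon')$ on each simplex. The map $b\varrho$ is homotopic to the identity along geodesics of length $O(\epsilon')$.

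Let $I$ be integration over the simplices of $\Sigma$, and let $W$ send a simplicial cochain to its Whitney form. On compatible families of smooth forms on the simplices, $WI$ is homotopic to the identity by an explicit integral operator which acts simplex by simplex \cite[Chapter~2]{Du}. Let $\mathcal R$ be a regularization operator of de Rham \cite[\S15]{dR}. It has a smooth kernel and is an average of pull-backs by diffeomorphisms as close to the identity as we wish.

Then $S=\varrho^*WIb^*\mathcal R$ satisfies (i) and (ii), with $j$ running through the simplices. The identity $dS=Sd$ reads
$$
\sum_{q_j=q}d\alpha_j\otimes\beta_j=(-1)^{q+1}\sum_{q_j=q+1}\alpha_j\otimes d\beta_j,
$$
which means $d\Theta=0$. The normalization of $\Theta$ follows from $S1=1$.
\qed

For the rest of this section fix $a_0\in A^-$ and build the centred charts from those of Proposition~\ref{analytic} for $f=a_0$. Then $\Pi_{y,x}$, and $\Phi_{b,x}$ for $b$ near $a_0$, extend holomorphically in $z$ to a fixed ball, smoothly in the parameters. We make the following choices, in this order.
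\begin{itemize}
\item A number $\theta<1$ and metrics on $\nu$ and $\fa$ such that the part $z\mapsto(g(z),c(z))$ of $\Phi_{a_0,x}$ has derivative of norm $<\theta$ at $0$. For this the metric on $\fa$ is scaled down.
\item A small compact neighbourhood $V$ of $a_0$ in which no other element has a fixed point, and a small $\rho>0$, such that the same bound holds for $\Phi_{b,x}$ with $b\in V$ and complex $|z|\le3\rho$.
\item An open neighbourhood $V_0$ of $a_0$ with $V_0e^t\subset V$ for $|t|\le\rho$, and radii $\theta\rho<\rho_0<\rho_1<\rho_2<\rho$.
\item A sufficiently small $\epsilon$ in Lemma~\ref{whitney}.
\end{itemize}

Let $Y_\rho$ be the manifold of pairs $(x,P)$ of a point $x$ and a plaque $P$ near $x$ with $|w_x(P)|<\rho$. Let $E_P$ be the space of flat sections of $E$ over $P$. Let $\CE_\rho$ be the Fr\'echet complex of smooth families $u(x,P)\in\wedge^\bullet T_x^*X\otimes E_P$, whose differential is the exterior derivative in $x$ at fixed $P$. Put $\CE=\CE_{\rho_0}$. For $a\in V_0$ define
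$$
\tilde a(x,P)=(f_{a,P}(x),aP),\qquad f_{a,P}(x)=ae^{t_x(P)}x .
$$
If $w_x(P)=(z,t)$ and $b=ae^t$, then $w_{bx}(aP)$ is the image of $(z,0)$ under $\Phi_{b,x}$. So $\tilde a$ maps $Y_\rho$ into $Y_{\theta\rho}$. For $\ph\in C_c^\infty(V_0)$ we get a chain map $\tilde L_\ph=\int\ph(a)\tilde a^*da:\CE\to\CE_\rho$.

Using an orthonormal basis, regard the ball of radius $\rho$ in $\CN_{x_j}$ as a subset of the torus $\mathbb T=(\R/2\pi\Z)^d$. Let $\CC=\bigoplus_jC^\infty(\mathbb T,E_{x_j})$, with the $j$-th summand in degree $q_j$. Take a smooth function $0\le\chi\le1$ which equals $1$ for $|w|\le\rho_1$ and is supported in $|w|<\rho_2$. Identifying $P$ with $w_{x_j}(P)$ and $E_P$ with $E_{x_j}$, define $\beta:\CE_\rho\to\CC$ and $\alpha:\CC\to\CE$ by
$$
(\beta u)_j(P)=\chi(P)\int_Xu(\cdot,P)\wedge\beta_j,\qquad(\alpha\sigma)(x,P)=\sum_j\alpha_j(x)\sigma_j(P).
$$
The {\bf transfer operators} are
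$$
\CT=\alpha\beta\tilde L_\ph\ \text{ on }\CE,\qquad\CM=\beta\tilde L_\ph\alpha\ \text{ on }\CC .
$$

\begin{lemma}\label{homotopy}
There are continuous chain maps $p^*:\Omega^\bullet\to\CE$ and $\iota^*:\CE\to\Omega^\bullet$ with $\iota^*p^*=1$, such that $\CT$ is chain homotopic to $p^*L_\ph\iota^*$.
\end{lemma}

\prf
Put $\iota(x)=(x,[x])$. Choose a smooth map $y(x,z)$ with $y(x,0)=x$ and $w_x(y(x,z))=(z,0)$. Put $p(x,P)=e^ty(x,z)\in P$, where $(z,t)=w_x(P)$. Then $p\iota={\rm id}$.

The operator $\alpha\beta$ applies $S$ to each $u(\cdot,P)$. Applying $h$ in the same way shows that it is homotopic to the restriction $\CE_\rho\to\CE$. Next, the maps
$$
(x,P)\mapsto\big(ae^ty(x,\tau z),\,aP\big),\qquad0\le\tau\le1,
$$
join $\tilde a$ to $\iota ap$ without moving the plaque. In the chart centred at $y(x,\tau z)$ the plaque $e^{-t}P$ has coordinates $((1-\tau)z,0)+O(|z|^2)$. So the image pair has norm at most $\theta|z|+O(|z|^2)$, and these maps preserve $Y_{\rho_0}$ as $\rho$ is small. Now integrate the usual homotopy formula against $\ph(a)\,da$.
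\qed

To write $\CM$ out, let $P$ have coordinates $w=(z,t)$ at $x_i$. Then $t_x(P)=t+\gamma(z)$, where $\gamma$ depends on $x$. Substitute $b=ae^{t_x(P)}$ for $a$. Then $f_{a,P}(x)=bx$ and $D_xf_{a,P}=D_xb\circ(1+d_x\gamma(z))$. The coordinate $F(w)$ of $aP$ at $x_j$ is obtained by applying in turn $\Pi_{x,x_i}$, the projection $(z,t)\mapsto(z,0)$, $\Phi_{b,x}$ and $\Pi_{x_j,bx}$. Hence
\begin{equation}\label{matrix}
(\CM\sigma)_i(w)=\sum_j\iint\chi(w)\,\ph\big(be^{-t-\gamma(z)}\big)\,M(z)\,\sigma_j(F(w))\,dx\,db ,
\end{equation}
where the integral is over $x\in\supp\beta_i$ and $b\in V$ with $bx\in\supp\alpha_j$. The maps $\gamma$, $F$ and the matrix $M$ depend continuously on $(x,b)$ and are independent of $t$, $\ph$ and $\chi$. They are holomorphic and uniformly bounded for $|z|<2\rho$. Since the $\Pi$'s are $O(\epsilon)$-close to the identity, we have $\|DF\|\le\theta$ there, and $F(0)=O(\epsilon)$.

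\begin{proposition}\label{spectrum}
The spaces $H^q_\la$ are finite dimensional and map isomorphically onto $\bar H^q_\la$. For $\mu\ne0$ the generalized $\mu$-eigenspace of $L_\ph$, on $H^q$ or on $\bar H^q$, is $\bigoplus_{\hat\ph(\la)=\mu}H^q_\la$. It is the $q$-th cohomology of a differential on the generalized $\mu$-eigenspace $\CC_\mu$ of $\CM$, which is finite dimensional.
\end{proposition}

\prf
Let $Q_N$ be the Fej\'er operator of order $N$ on $\CC$. It has rank $O(N^d)$ and norm $\le1$ on $C^k$, and $1-Q_N:C^k\to C^{k-1}$ has norm $O(N^{-1/2})$. Differentiating (\ref{matrix}) $k$ times gives
\begin{equation}\label{LY}
\|\CM(1-Q_N)\|_{C^k\to C^k}\le C\|\ph\|_{L^1}\theta^k+C_k\|\ph\|_{C^k}N^{-1/2},
\end{equation}
with $C$ independent of $k$. So on $C^k$ the operator $(1-\zeta\CM)^{-1}$ is meromorphic, with principal parts of finite rank, on a disc whose radius tends to infinity with $k$.

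We use the following standard remark. Suppose an operator has such resolvents on two Banach spaces, one continuously and densely included in the other. Then the resolvents agree on the smaller space, by continuation from $\zeta=0$. So the spectral projections, being of finite rank, have the same range on both spaces.

Therefore $(1-\zeta\CM)^{-1}$ is meromorphic on $\C$ as an operator on $\CC$, with principal parts of finite rank. The same then holds on $\CE$ for
\begin{equation}\label{res}
(1-\zeta\CT)^{-1}=1+\zeta\,\alpha(1-\zeta\CM)^{-1}\beta\tilde L_\ph .
\end{equation}
The spectral projection splits $\CE$ into two closed subcomplexes $\CE_\mu\oplus\CE'$. Here $\CE_\mu$ is the generalized eigenspace of $\CT$, which $\alpha$ identifies with $\CC_\mu$, and $\CT-\mu$ has a continuous inverse on $\CE'$. So $H^q(\CE_\mu)$ is the generalized eigenspace of $\CT$ both on the cohomology and on the reduced cohomology of $\CE$. By Lemma~\ref{homotopy}, $\iota^*$ identifies it with that of $L_\ph$, both on $H^q$ and on $\bar H^q$.

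On this finite dimensional subspace of $\bar H^q$ the group $A$ acts continuously. So it splits into generalized weight spaces, whose weights satisfy $\hat\ph(\la)=\mu$. Conversely, consider the commutative algebra of operators on $\Omega^\bullet$ given by compactly supported distributions on $A$. The operator $L_\ph-\hat\ph(\la)$ lies in the ideal generated by $a_0^*-\la(a_0)$ and the $s-d\la(s)$, because
$$
(e^s)^*-\la(e^s)=(s-d\la(s))\int_0^1\la(e^{(1-\tau)s})\,(e^{\tau s})^*\,d\tau .
$$
So every element of $H^q_\la$ or $\bar H^q_\la$ is killed by a power of $L_\ph-\hat\ph(\la)$. For each $\la$ there is a $\ph$ with $\hat\ph(\la)\ne0$, and all claims follow.
\qed

Let $R\ge1$. We say that a smooth function $u$ is of {\bf type} $(C_0,R)$ if
$$
\|D^ju\|_\infty\le C_0\,(C_0k^2/R)^j\qquad\text{for all integers }k\ge R\text{ and }0\le j\le k .
$$
Such functions are constructed as in \cite[sect.~1.3]{Ho}. For small $\delta>0$ put $d_j=\delta R/(R+j)^2$. Let $\psi_R$ be the convolution of the uniform probability densities on the cubes $[-d_j,d_j]^m$, $j=1,2,\dots$. It is supported in $[-\delta,\delta]^m$. A derivative placed on the $j$-th factor costs $1/d_j$. So $R^{-m}\psi_R$, and the convolution of $\psi_R$ with a given bounded function, are of type $(C_0,R)$ with $C_0$ independent of $R$. In particular $\chi$ can be chosen of this type.

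\begin{lemma}\label{gevrey}
Let $\ph$ and $\chi$ be of type $(C_0,R)$. Then the nonzero eigenvalues of $\CM$, repeated with multiplicity and ordered by decreasing modulus, satisfy
$$
|\mu_k|\le\exp\big(CR-c\sqrt R\,k^{1/(2d)}\big),
$$
with $C,c>0$ independent of $R$. In each degree their sum equals the sum of the diagonal entries of $\CM$ in the Fourier basis.
\end{lemma}

\prf
The Fourier matrix entries $\CM_{m,m'}$, for $m,m'\in\Z^d$, are integrals over $(x,b)$ of
$$
(2\pi)^{-d}\int u\,e^{i\phi}\,dw,\qquad\phi=m'\cdot F(w)-m\cdot w,\quad u=\chi(w)\ph(be^{-t-\gamma(z)})M(z).
$$
So they are bounded. Fix $\theta<\theta_1<1$ and suppose $|m|>\theta_1|m'|$. Let $\partial$ be the derivative in the direction $m/|m|$. Then $g=|m|/\partial\phi$ is holomorphic for $|z|<2\rho$ and bounded by $(1-\theta/\theta_1)^{-1}$. Integrating by parts $k$ times replaces $u$ by $|m|^{-k}(i\partial\circ g)^ku$.

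Let $k\ge R$ and $B=k^2/R\ge k$. The value of $(\partial\circ g)^ku$ at a point $w_0$ does not change if $\chi$ and $\ph$ are replaced by their Taylor polynomials of degree $k$ at the relevant points. After this replacement $u$ is holomorphic and bounded by $Ce^{Ck}$ on the complex ball of radius $\rho k/B$ around $w_0$. Apply Cauchy's inequality $k$ times, reducing the radius by $\rho/B$ each time. This bounds the value by $C(C_1B)^k$, so that
$$
|\CM_{m,m'}|\le C\big(C_1k^2/(R|m|)\big)^k .
$$
Take for $k$ the integer part of $\sqrt{R|m|/(eC_1)}$ if this is $\ge R$, and use the trivial bound otherwise. We get
$$
|\CM_{m,m'}|\le Ce^{R-2c_1\sqrt{R|m|}}\qquad\text{for }|m|>\theta_1|m'| .
$$

Let $\mathcal H\subset\CC$ be the Hilbert space with squared norm $\sum_me^{2c_1\sqrt{R|m|}}|\hat\sigma(m)|^2$. Distinguishing the cases $|m|>\theta_1|m'|$ and $|m|\le\theta_1|m'|$, we see that in the orthonormal Fourier basis of $\mathcal H$ the entries of $\CM$ are at most
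$$
Ce^R\exp\big(-2c_2\sqrt{R|m|}-2c_2\sqrt{R|m'|}\big).
$$
So $\CM$ is the product of the diagonal operator with entries $e^{-c_2\sqrt{R|m|}}$ and an operator of norm $\le Ce^R$. Its singular values are therefore at most $\exp(CR-c_3\sqrt R\,k^{1/(2d)})$, and it is of trace class.

By Weyl's inequality $|\mu_k|^k$ is at most the product of the first $k$ singular values. By Lidskii's theorem the trace is the sum of the eigenvalues. For both see \cite{Si}. By the remark in the previous proof, the nonzero eigenvalues on $\mathcal H$ and on $\CC$ are the same, with multiplicities.
\qed

\begin{proposition}\label{local}
If $\ph\in C_c^\infty(V_0)$ is of some type $(C_0,R)$, then
$$
\sum_q(-1)^q\sum_\la\dim H^q_\la\ \hat\ph(\la)=L(a_0)\,\ph(a_0).
$$
\end{proposition}

\prf
By Proposition~\ref{spectrum} and Lemma~\ref{gevrey} the left hand side converges absolutely and equals the alternating sum of the diagonal Fourier entries of $\CM$. The estimates in the last proof allow us to sum under the integral in (\ref{matrix}).

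For an operator $\sigma\mapsto u\cdot\sigma\circ F$ the diagonal sum is the Fourier series, evaluated at $0$, of the push-forward of $\tr u(w)\,dw$ under the embedding $w\mapsto w-F(w)$. So it equals
$$
\frac{\tr u(w_*)}{\det(1-DF(w_*))},
$$
where $w_*$ is the unique fixed point of $F$. As $w_*=O(\epsilon)$, we have $\chi(w_*)=1$.

In a term of (\ref{matrix}) with $i=j$ the points $x$ and $bx$ have distance at most $2\epsilon$. Since $\epsilon$ is small, $x$ is close to some $x_0\in\Fix(a_0)$, and $b=a_0e^s$ with $s$ small. Put $\tau=s+\vartheta(x)$ and $P=e^\tau[x_0]$. Then $t_x(P)=s$, so $be^{-t_x(P)}=a_0$, and $a_0P=P$. Hence $w_*$ is the coordinate of $P$. The map $DF(w_*)$ kills $\fa$ and induces on the quotient a map conjugate to $Da_0|_{\nu_{x_0}}$. So the alternating sum over $j$ of the integrands at $(x,s)$ is
$$
\ph(a_0)\wt(a_0,x_0)\sum_j(-1)^{q_j}\big(f_{a_0,P}^*\alpha_j\wedge\beta_j\big)(x)\ ds .
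$$
Now $f_{a_0,P}(x')=a_0e^{\tau-\vartheta(x')}x'$. By Lemma~\ref{whitney}\,(iii) the sum over $j$ is therefore the restriction of $\Psi^*\Theta$ to the slice on which $s+\vartheta$ is constant. Thus the integrand is
$$
\ph(a_0)\wt(a_0,x_0)\ \Psi^*\Theta\wedge(ds_1+\eta_1)\wedge\dots\wedge(ds_r+\eta_r).
$$
The terms containing some $ds_i$ integrate to zero by Stokes' theorem.
\qed

The next lemma will allow test functions whose support reaches the boundary of $A^-$. Fix a hermitian metric on $E$.

\begin{lemma}\label{walls}
If $H^q_\la\ne0$, then $|\la(a_0)|\le C(1+\|Da_0\|)^n\,\|a_0^{-1}|_E\|$, where $C$ is independent of $\la$ and of $a_0\in A^-$.
\end{lemma}

\prf
For $a=a_0$ and $P=[x]$ we have $D_xf_{a,P}=D_xa_0\circ(1-{\rm pr})$, where ${\rm pr}:TX\to\fa$ comes from the fixed splitting of $\CN$. So for $V$ and $\rho$ small we have $\|Df_{a,P}\|\le C(1+\|Da_0\|)$, and $a^{-1}:E_{aP}\to E_P$ has norm at most $2\|a_0^{-1}|_E\|$. By Lemma~\ref{whitney}\,(ii) the norm of $\CM$ on $C^0$ is at most $\|\ph\|_{L^1}$ times a bound of the asserted form. This norm bounds $|\hat\ph(\la)|$ by Proposition~\ref{spectrum}. Now let $\ph\ge0$ tend to $\delta_{a_0}$.
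\qed

\section{The Lefschetz formula}

We define the trace on tangential cohomology as the sum of the eigenvalues:
$$
\tr\big(L_\ph\mid H^q(\CF,E)\big):=\sum_\la\dim H^q_\la\ \hat\ph(\la).
$$
By Proposition~\ref{spectrum} the reduced cohomology gives the same series.

\begin{theorem}\label{first} (Lefschetz formula, general version)
Assume (A1) and (A2).
\begin{itemize}
\item[(a)] Fix $a_0\in A^-$ and put $\|\la\|=|d\la|+\big|\log|\la(a_0)|\big|$. Then
$$
\sum_{\|\la\|\le R}\dim H^q_\la=O(R^d)\qquad\text{as }R\to\infty .
$$
\item[(b)] Let $\ph\in C_c^{d+1}(A)$ vanish outside $A^-$ together with its derivatives of order $\le d+1$. Then each series $\tr(L_\ph\mid H^q(\CF,E))$ converges absolutely.
\item[(c)] Suppose further that only finitely many elements of $A^-\cap\supp\ph$ have fixed points. This is automatic if $\supp\ph\subset A^-$. Then
$$
\sum_q(-1)^q\tr\big(L_\ph\mid H^q(\CF,E)\big)=\sum_{a\in A^-}L(a)\,\ph(a).
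$$
\end{itemize}
\end{theorem}

\prf
(a) Put $\ph(a_0e^s)=R^{-r}\psi_R(s)$, with $\delta$ so small that $\supp\ph\subset V_0$. Writing $d\la=(\la_1,\dots,\la_r)$ we have
$$
\hat\ph(\la)=R^{-r}\la(a_0)\prod_{j\ge1}\prod_{i=1}^r\frac{\sinh(d_j\la_i)}{d_j\la_i}.
$$
Since $d_jR\le\delta$ and $\sum_j(d_jR)^2\le\delta^2R$, we get $|\hat\ph(\la)|\ge e^{-CR}$ for $\|\la\|\le R$. By Lemma~\ref{gevrey} the operator $\CM$ has $O(R^d)$ eigenvalues of at least this modulus. Now apply Proposition~\ref{spectrum}.

(b) We may assume that $\ph$ is supported in a fixed compact subset of one component $a_0A^0$, with $a_0\in A^-$. We claim that for all $\la$ with $H^q_\la\ne0$,
\begin{equation}\label{decay}
|\hat\ph(\la)|\le C\,\|\ph\|_{C^{d+1}}\,(1+\|\la\|)^{-d-1}.
\end{equation}
By Lemma~\ref{walls} these characters are uniformly bounded on $\supp\ph$ and at $a_0$. So integration by parts gives (\ref{decay}) with $|d\la|$ in place of $\|\la\|$. This suffices unless $\|\la\|$ is large and $|d\la|\le c\|\la\|$ for a small constant $c$. In that case $|\la(a_0)|\le e^{-(1-c)\|\la\|}$, hence $|\la(a)|\le e^{-\|\la\|/2}$ on the support, and (\ref{decay}) holds again. With (a) we see that the series converges absolutely and is continuous in $\ph$ for the $C^{d+1}$-norm.

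(c) First let $\supp\ph\subset A^-$. The finiteness then follows from Lemma~\ref{fix}. By a partition of unity we may assume that $\ph$ is supported in one of the sets $V_0$. Its convolutions with $\psi_1$ converge to it in $C^{d+1}$ as $\delta\to0$, and Proposition~\ref{local} applies to them. The claim follows by continuity.

In general, multiply $\ph$ by a cutoff supported in $A^-$ which equals $1$ at distance $\ge\delta$ from the complement and has $j$-th derivatives $O(\delta^{-j})$. Within distance $\delta$ of the complement we have $D^j\ph=o(\delta^{d+1-j})$. So the products converge to $\ph$ in $C^{d+1}$, and both sides pass to the limit.
\qed

In the second version we consider Anosov actions. Let $A=\R^r\times\Z^l$ act locally freely with a continuous invariant splitting $TX=T_s\oplus\fa\oplus T_u$. Let $W$ be the set of all $a$ some positive power of which contracts $T_s$ and expands $T_u$, and assume $W\neq\emptyset$.

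\begin{theorem}\label{second} (Lefschetz formula, Anosov version)
Assume that the unstable foliation $\CF_u$, tangent to $T_u$, is smooth. Then for $\ph\in C_c^{d+1}(W)$ the expression
$$
\sum_q(-1)^q\tr\big(L_\ph\mid H^q(\CF_u,E)\big)
$$
equals
$$
\sum_{(a,Z)}\vol(Z)\,\frac{\sgn\det(1-Da\mid T_u)\ \tr(a^{-1}\mid E)}{\det(1-Da\mid T_s)}\ \ph(a).
$$
Here $Z$ runs through the compact $A^0$-orbits and $a$ through the elements of $W$ which fix $Z$ pointwise.
\end{theorem}

\prf
We have $\nu\cong T_s$ and $W\subset A^-$. At a fixed point of $a\in W$ the map $1-Da$ is invertible on $TX/\fa$. So the $A^0$-orbits are open in the compact set $\Fix(a)$. They are therefore compact and finite in number. Now apply Theorem~\ref{first} and Proposition~\ref{clean}, noting that $\det(1-Da\mid T_s)>0$.
\qed

For $A=\R$ this is the formula conjectured by Guillemin and Patterson, and for $A=\Z$ it is formula (1) of \cite{DD}.

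\medskip
{\bf Example:} For the geodesic flow of a compact hyperbolic surface we have $d=2$. A Laplace eigenvalue $\frac14+\tau^2$ with $\tau>0$ contributes the characters $e^{(1/2\pm i\tau)t}$ to $H^1$, see \cite{Gu,Ju}. By Weyl's law the exponent in Theorem~\ref{first}\,(a) cannot be lowered.
\medskip

Finally we turn to compact quotients. Let $G$ be any Lie group, $\fg$ its real Lie algebra and $\Gamma$ a uniform lattice. Let $A\ne1$ be a {\bf split torus} in $G$, by which we mean a connected abelian subgroup such that $\fa$ acts on $\fg$ faithfully and diagonalizably over $\R$. Fix a component of the complement of the root hyperplanes in $\fa$, and let $W\subset A$ be its image. Let $\fn$ and $\bar\fn$ be the sums of the root spaces whose roots are negative, respectively positive, on this chamber.

The Killing form is positive definite on $\fa$. Let $\fm$ be the orthogonal complement of $\fa$ in its centralizer $\fl$. It contains $[\fl,\fl]$, so $\fm\oplus\fn$ is a subalgebra, and
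$$
\fg=\bar\fn\oplus\fa\oplus\fm\oplus\fn .
$$
Let $K$ be a compact subgroup which centralizes $A$ and acts freely on $\Gamma\bs G$. Freeness is automatic if $K=1$ or if $\Gamma$ is torsion free. The Lie algebra $\fk$ acts with trace zero on each root space, so $\fk\subset\fm$.

Let $(\sigma,V_\sigma)$ be a finite dimensional $(\fm,K)$-module, on which we let $\fn$ and $A$ act trivially. Let $\omega$ be a finite dimensional representation of $\Gamma$, not necessarily unitary. Write $C^\infty(\Gamma\bs G,\omega)$ for the smooth functions on $G$ with $u(\gamma g)=\omega(\gamma)u(g)$. The group $A$ acts on $X=\Gamma\bs G/K$ by right translation. For a component $Z$ of $\Fix(a)$ choose a point $\Gamma gK\in Z$ and elements $\gamma_Z\in\Gamma$, $k_Z\in K$ with $g^{-1}\gamma_Zg=ak_Z$.

\begin{theorem}\label{third} (Lefschetz formula, homogeneous version)
Let $\ph$ be a compactly supported function on $A$ which vanishes outside $W$ and is $\dim\fa+\dim\bar\fn+1$ times continuously differentiable. Then
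$$
\sum_q(-1)^q\sum_\la\dim H^q\big(\fm\oplus\fn,K;\,C^\infty(\Gamma\bs G,\omega)\otimes V_\sigma\big)_\la\ \hat\ph(\la)
$$
converges absolutely and equals
$$
(-1)^{\dim\fn}\sum_{a\in W}\ \sum_{Z}\Eul(Z)\,
\frac{\det(k_Z\mid\fn)\,\tr\omega(\gamma_Z)\,\tr\sigma(k_Z)}{\det\big(1-(ak_Z)^{-1}\mid\bar\fn\big)}\ \ph(a),
$$
where $Z$ runs through the components of $\Fix(a)$.
\end{theorem}

\prf
Let $\CF$ be the foliation of $X$ given by $(\fm\oplus\fn)/\fk$, and let $E$ be the bundle given by $\omega\otimes\sigma$. Then $\Omega^\bullet$ is the relative Lie algebra complex in the statement. Right translation by $a$ has differential $\Ad(a)^{-1}$, and $\nu$ is the bundle given by $\bar\fn$. So (A1) holds, $W\subset A^-$, and $d=\dim\fa+\dim\bar\fn$.

Let $g^{-1}\gamma g=ak$. For $Y$ in an $AK$-stable complement of $\fk$ in $\fg$ we have
$$
\Gamma g\exp(Y)aK=\Gamma g\exp\big(\Ad(ak)^{-1}Y\big)K .
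$$
So near a fixed point $a$ acts as a semisimple linear map, and Proposition~\ref{clean} applies. This map is contracting on $\bar\fn$, orthogonal on $\fl/\fk$ and expanding on $\fn$. Hence the sign in that proposition is $(-1)^{\dim\fn}\det(k\mid\fn)$. A section of $E$ satisfies $u(ga)=(\omega(\gamma)\otimes\sigma(k))u(g)$, which gives the weight.

It remains to check the finiteness condition in Theorem~\ref{first}\,(c). We may take $g$ in a fixed compact set, so only finitely many $\gamma$ occur for $a\in\supp\ph$. The values of the roots on $a$ are among the moduli of the eigenvalues of $\Ad(\gamma)$. As the roots span $\fa^*$, this leaves finitely many $a$.
\qed

For semisimple $G$, with $K$ maximal compact in the centralizer of $A$, the components $Z$ correspond to the manifolds $X_\gamma$ of \cite{D1}. The Killing form then identifies $\bar\fn$ with the dual of $\fn$, so the denominator is $\det(1-ak_Z\mid\fn)$, as it is there.

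\section{Interpretation of the trace}

A sum of eigenvalues deserves to be called a trace only if the generalized eigenvectors account for the whole space. We show that they do. The argument follows the pattern of the classical completeness theorems of Carleman and Keldysh.

\begin{proposition}\label{dense}
Under (A1) and (A2) the subspace $\bigoplus_\la\bar H^q_\la$ is dense in $\bar H^q$.
\end{proposition}

\prf
Let $\ell$ be a continuous linear form on $\bar H^q$ which vanishes on all $\bar H^q_\la$. Let $u\in\Omega^q$ be closed and put $f(s)=\ell((e^s)^*u)$ for $s\in\fa$. By the Hahn--Banach theorem it suffices to show $f=0$.

Fix $a_0$ and $\chi$ as in sect.~\ref{transfer}. On closed forms $\ell$ is bounded for some $C^j$-norm. For that norm, $\ell_{m,s}=\ell\circ(a_0^{-m}e^s)^*$ is bounded by $Ce^{C_1(m+|s|)}$, where $m\ge0$. On functions on $\fa$ we use the norm $\|f\|=\sup|f(s)|e^{-C_1|s|}$.

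Take $\psi\ge0$ in $C_c^\infty(\fa)$ with integral $1$. For a large integer $R$ put
$$
\ph(a_0e^s)=R^r\psi(Rs),\qquad\CA f(s)=\int R^r\psi(Rs')f(s+s')\,ds' .
$$
Then $\|\CA\|\le2$ and $\CA^mf(s)=\ell_{m,s}(L_\ph^mu)$. We claim that there is an integer $l\ge1$ such that for all $m$ and all large $R$,
\begin{equation}\label{small}
\|\CA^mf\|\le e^{R^l}\,100^{-m}.
\end{equation}

Put $\zeta_0=100e^{C_1}$. Let $\ell'$ be one of the forms $\ell_{m,s}$, divided by its bound and extended to all $C^j$-forms with norm $\le1$. Consider
$$
g(\zeta)=\ell'\big(\iota^*(1-\zeta\CT)^{-1}p^*u\big).
$$
Its Taylor coefficients at $0$ are the values of $\ell'$ on $u,L_\ph u,L_\ph^2u,\dots$. The principal parts of $(1-\zeta\CT)^{-1}p^*u$ consist of closed elements of the spaces $\CE_\mu$, and $\ell'\iota^*$ kills these. So $g$ is entire.

By (\ref{LY}) we can fix $k>j$ and take for $N$ a fixed power of $R$ such that $\CM'=\CM(1-Q_N)$ has norm $\le1/(4\zeta_0)$ on $C^k$. For $|\zeta|\le2\zeta_0$ put $B=\zeta(1-\zeta\CM')^{-1}\CM$. Then
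$$
(1-\zeta\CM)^{-1}=\big(1+B(1-Q_NB)^{-1}Q_N\big)(1-\zeta\CM')^{-1}.
$$
Here $1-Q_NB$ is inverted on the range of $Q_N$, where it is a matrix whose size and entries are bounded by a power of $R$. By Cramer's rule and (\ref{res}) we get $g=g_1/g_2$, where $g_2(0)=1$ and both $g_i$ are holomorphic and bounded by $\exp(R^{l'})$ for $|\zeta|\le2\zeta_0$, with $l'$ fixed.

By Jensen's inequality the mean of $\log^+|g|$ over $|\zeta|=2\zeta_0$ is at most $2R^{l'}$. As $\log|g|$ is subharmonic, it is at most $6R^{l'}$ for $|\zeta|\le\zeta_0$. Cauchy's inequalities now give (\ref{small}).

Let $f_\delta$ be the convolution of $f$ with the function whose Fourier transform is $\exp(-\delta\sum_i\tau_i^{2l})$. Shifting the contour in the Fourier integral shows that the derivatives of order $m$ of $f_\delta$ have norm at most $C^{m+1}m^{m/(2l)}$, where $C$ depends on $\delta$. Hence for $m=R^l$,
$$
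\|(1-\CA)^mf_\delta\|\le C\big(Cm^{1/(2l)}/R\big)^m=C\big(CR^{-1/2}\big)^m,
$$
while (\ref{small}) gives $\|\CA^mf_\delta\|\le C(e/100)^m$. Each term in the expansion of $1=(\CA+(1-\CA))^{2m}$ contains $\CA^m$ or $(1-\CA)^m$ as a factor. Therefore
$$
\|f_\delta\|\le12^m\big(\|\CA^mf_\delta\|+\|(1-\CA)^mf_\delta\|\big),
$$
which tends to zero as $R\to\infty$. So $f_\delta=0$, and letting $\delta\to0$ we get $f=0$.
\qed

\begin{thebibliography}{99}

\bibitem{AK} J.~A.~\'Alvarez L\'opez, Y.~A.~Kordyukov: {\it Lefschetz distribution of Lie foliations.} arXiv:math/0703753.

\bibitem{D1} A.~Deitmar: {\it Torus actions on compact quotients.} arXiv:dg-ga/9604008.

\bibitem{D2} A.~Deitmar: {\it A Lefschetz formula for higher rank.} arXiv:math/0505403.

\bibitem{D3} A.~Deitmar: {\it Lefschetz formulae and zeta functions.} arXiv:math/0508642.

\bibitem{DD} A.~Deitmar, C.~Deninger: {\it A dynamical Lefschetz trace formula for algebraic Anosov diffeomorphisms.} arXiv:math/0204192.

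\bibitem{DS} C.~Deninger, W.~Singhof: {\it A counterexample to smooth leafwise Hodge decomposition for general foliations and to a type of dynamical trace formulas.} Ann. Inst. Fourier 51 (2001), 209--219.

\bibitem{dR} G.~de Rham: {\it Differentiable Manifolds.} Springer 1984.

\bibitem{Du} J.~L.~Dupont: {\it Curvature and Characteristic Classes.} Lecture Notes in Math. 640, Springer 1978.

\bibitem{GGHW} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert, T.~Weich: {\it Ruelle--Taylor resonances of Anosov actions.} arXiv:2007.14275.

\bibitem{Gu} V.~Guillemin: {\it Lectures on spectral theory of elliptic operators.} Duke Math. J. 44 (1977), 485--517.

\bibitem{GK} M.~Guysinsky, A.~Katok: {\it Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations.} Math. Res. Lett. 5 (1998), 149--163.

\bibitem{Ho} L.~H\"ormander: {\it The Analysis of Linear Partial Differential Operators I.} Springer 1983.

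\bibitem{J1} M.~J\'ez\'equel: {\it Local and global trace formulae for smooth hyperbolic diffeomorphisms.} arXiv:1712.06322.

\bibitem{J2} M.~J\'ez\'equel: {\it Global trace formula for ultra-differentiable Anosov flows.} arXiv:1901.09576.

\bibitem{J3} M.~J\'ez\'equel: {\it Bound on the number of Ruelle resonances for Gevrey hyperbolic flows.} arXiv:2604.13702.

\bibitem{Ju} A.~Juhl: {\it Cohomological Theory of Dynamical Zeta Functions.} Progress in Math. 194, Birkh\"auser 2001.

\bibitem{Pa} S.~J.~Patterson: {\it On Ruelle's zeta-function.} Israel Math. Conf. Proc. 3 (1990), 163--184.

\bibitem{Ru} D.~Ruelle: {\it Zeta-functions for expanding maps and Anosov flows.} Invent. Math. 34 (1976), 231--242.

\bibitem{Si} B.~Simon: {\it Trace Ideals and Their Applications.} 2nd ed., Amer. Math. Soc. 2005.

\bibitem{St} S.~Sternberg: {\it Local contractions and a theorem of Poincar\'e.} Amer. J. Math. 79 (1957), 809--824.

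\end{thebibliography}

\end{document}
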